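\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\pr}{pr}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\A{\mathbb{A}}
\def\bB{\mathbb{B}}
\def\bT{\mathbb{T}}
\def\bV{\mathbb{V}}
\def\oh{\mathcal{O}}
\def\cA{\mathcal{A}}
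\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}
\def\cZ{\mathcal{Z}}
\def\fa{\mathfrak{a}}
\def\fc{\mathfrak{c}}
\def\fp{\mathfrak{p}}
\def\SL{\mathrm{SL}}

\begin{document}

\title[Special divisors and Tate--Shafarevich groups]{Special divisors and finiteness of Tate--Shafarevich groups of Hecke characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\psi$ be an algebraic Hecke character of weight zero of a CM field. We prove that the Bloch--Kato Tate--Shafarevich groups of $\psi$ and $\psi(1)$, taken over all primes at once, are finite. There is no hypothesis on the field, the conductor or the infinity type; in particular $\psi$ need not be critical. The same finiteness follows for the near-central twists of the even cohomology of Fermat hypersurfaces and of CM abelian varieties over CM fields. The proof evaluates relations among special divisors on a Picard modular surface at a CM point.
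\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}

Let $K$ be a CM field, and let $\psi$ be an algebraic Hecke character of $K$ of weight zero with values in a number field $E$. Thus, for $\alpha$ congruent to $1$ modulo the conductor,
\[
\psi((\alpha))=\prod_{\tau\colon K\to\C}\tau(\alpha)^{n_\tau},\qquad n_\tau+n_{\bar\tau}=0 .
\]
Write $\oh=\oh_E$. Each prime $\lambda$ of $E$ gives a character $\psi_\lambda\colon G_K\to\oh_\lambda^\times$ and a Bloch--Kato Selmer group \cite{BK}
\[
\Sel_\lambda(K,\psi)=H^1_f\big(K,(E_\lambda/\oh_\lambda)(\psi)\big).
\]
The full Selmer group is $\Sel(K,\psi)=\bigoplus_\lambda\Sel_\lambda(K,\psi)$. The Tate--Shafarevich group $\Sha(K,\psi)$ is its quotient by the maximal divisible subgroup. We use the same notation for Tate twists of $\psi$ and for other motives.

\begin{theorem}\label{thm:main}
For every CM field $K$ and every algebraic Hecke character $\psi$ of $K$ of weight zero, the group $\Sel(K,\psi)$ is finite.
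\end{theorem}

Equivalently, $\Sel_\lambda(K,\psi)=0$ for all but finitely many $\lambda$, and $H^1_f(K,E_\lambda(\psi))=0$ for every $\lambda$. For $\psi=1$ this is the finiteness of the class group. Each primary part of $\Sha$ is finite by definition, so the finiteness of $\Sha$ is a statement about almost all primes simultaneously, on which rational Selmer groups give no information. It involves the primes which are not ordinary for $K$, and these have positive density however much $K$ is enlarged.

\subsection{The Bloch--Kato conjectures}

The Tamagawa number conjecture \cite{BK,FPR} expresses the leading term of a motivic $L$-function through the order of $\Sha$, and the finiteness of this group is part of the conjecture. Theorem \ref{thm:main} establishes that part at both near-central points. It also gives the predicted rank.

\begin{corollary}\label{cor:twist}
The group $\Sha(K,\psi(1))$ is finite, and for every $\lambda$ we have
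\[
\dim_{E_\lambda}H^1_f(K,E_\lambda(\psi)(1))=\ord_{s=0}L(\psi^{-1},s).
\]
\end{corollary}

For $\psi\neq1$ this order of vanishing is the number of pairs $\{\tau,\bar\tau\}$ with $n_\tau=0$. It can be arbitrarily large, and it is zero exactly when $\psi$ is critical.

\begin{corollary}\label{cor:geom}
Let $Y$ be a smooth projective variety over a number field $k$. Suppose that over some CM field $K\supset k$ it becomes a product of diagonal hypersurfaces and of abelian varieties with complex multiplication defined over $K$. Then, for every $i$, the groups
\[
\Sel(k,H^{2i}(Y)(i))\qquad\text{and}\qquad \Sha(k,H^{2i}(Y)(i+1))
\]
are finite.
\end{corollary}

This applies, for instance, to the Fermat hypersurfaces over $\Q$ of every degree and dimension. The second group is the one which occurs in the conjecture for $K_1(Y)$.

When $K$ is imaginary quadratic, every $\psi$ of infinite order is critical, and its Selmer groups can be studied with elliptic units \cite{Rubin} or as adjoint Selmer groups of modular forms \cite{DFG}. For general $K$, the anticyclotomic Iwasawa theory of Hida--Tilouine \cite{HT} and Hida \cite{Hida} requires $p$ to be ordinary for $K$, as does the Euler system of Lee \cite{Lee}. Newton and Thorne \cite{NT} obtained vanishing results for $H^1_f(K,E_\lambda(\psi))$, with $\psi$ anticyclotomic and critical, by realizing $\psi$ in the adjoint representation of a Hilbert modular form. The later results on adjoint Selmer groups \cite{Thorne,AHTW} also assume regular weight. A non-critical $\psi$ corresponds instead to a form of partial weight one.

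\subsection{Strategy of proof}

We follow the method of Flach \cite{Flach92} and Mildenhall \cite{Mild}, in which a Selmer group of weight $0$ is bounded using classes of weight $-2$ with prescribed ramification. After a base change, the proof has four steps.

First we construct the classes. Let $X$ be a compact Picard modular surface attached to $K$, and let $x$ be a CM point. We choose a local system on $X$ which has no cohomology in degrees $0$ and $1$, and whose fiber at $x$ maps onto $\psi$. A topological relation among special divisors $Z(t)$ with coefficients in this local system gives a class in $H^1$ of their complement. Its value at $x$ is a Galois cohomology class for $\psi(1)$. One relation serves for all $\lambda$ prime to the level.

Second, we compute the ramification of these classes, including at the places above $p$. The contribution of $Z(t)$ is the $t$-th coefficient of a product $\theta\cdot\cE$ (Proposition \ref{prop:boundary}). Here $\theta$ is a theta series, and $\cE$ counts homomorphisms between the reductions of two CM abelian varieties.

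Third, we show that a complex linear form which kills the ramification of all our classes turns $\cE$ into a Hilbert modular form, and that the shape of its coefficients forces this form to be zero. Since the integral cohomology of $X$ is finitely generated, the conclusion then holds integrally after inverting one integer (Theorem \ref{thm:flach}).

Finally, global duality shows that a Selmer class is locally trivial at the inert places, and the Chebotarev density theorem shows that it vanishes.

Several of these ideas have earlier forms. Relations were evaluated at CM points by Gross--Zagier \cite[Ch.~V]{GZ}. Local terms of the shape ``intersection number times Tate vector'' come from Brylinski's heights for local systems \cite{Bry}. Both appear in \cite{LS} for coefficients twisted by a fixed CM elliptic curve, a device due to \cite{BDP}. The series $\cE$ is a version with coefficients of the series of \cite{KRY}, and the factorization $\theta\cdot\cE$ is as in \cite{BHY}. Division by theta series is used in \cite{YZZ,Ehlen}. The third step is modeled on the description of generalized eigenforms by Galois cocycles, as in \cite{DLR}.

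\subsection{Assumptions}

The base field must be CM because our classes separate places only in abelian extensions of CM fields. We do not treat twists of $\psi$ by arbitrary Artin representations. We also do not compute the order of $\Sha$, and we construct our classes in \'etale cohomology only, not in $K$-theory.

\subsection{Notations and conventions}

Number fields are subfields of $\C$. We write $F$ for the maximal real subfield of $K$, and $c$ or a bar for complex conjugation. The prime below $\lambda$ is $p$. For a finite place $w$, we write $\oh_w$ for the completed local ring, $k_w$ for the residue field, and $\ell$ for its characteristic. The local condition defining $\Sel_\lambda$ at a place $v$ is the image of $H^1_f(K_v,E_\lambda(\psi))$. Thus $\Sel_\lambda$ is cofinitely generated, of corank $\dim H^1_f(K,E_\lambda(\psi))$.

A formal series $g=\sum_t g[t]q^t$ is always indexed by totally nonnegative elements of a fractional ideal of $F$. A Hilbert modular form is a holomorphic form on some congruence subgroup of $\SL_2(F)$, identified with its expansion in $q^t=e^{2\pi i\operatorname{tr}(tz)}$.

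\subsection{Outline}

Section \ref{s:hecke} makes the preliminary base change. Section \ref{s:cm} treats the two CM abelian varieties. Section \ref{s:divisors} constructs the cohomology classes, and Section \ref{s:local} computes their ramification. Section \ref{s:series} studies the series $\cE$. Theorem \ref{thm:main} is proved in Section \ref{s:selmer}, and the corollaries in Section \ref{s:cor}.

\section{Hecke characters}\label{s:hecke}

If $K'/K$ is finite, the kernel of $\Sel(K,\psi)\to\Sel(K',\psi)$ is killed by $[K':K]$, so it is finite. We may therefore enlarge $K$, and we may clearly enlarge $E$. If $\psi$ has finite order, Theorem \ref{thm:main} reduces in this way to the finiteness of a class group. From now on $\psi$ has infinite order, so some $n_\tau$ is non-zero.

Suppose that $K/\Q$ is Galois, so that $c$ is central in $\Gal(K/\Q)$. Call a rational prime \emph{inert} if $c$ lies in its decomposition groups, and \emph{split} otherwise. In the second case every place of $F$ above the prime splits in $K$, and in the first case none does. We use the same words for any place above such a prime.

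\begin{lemma}\label{lem:reduction}
After replacing $K$ by a finite CM extension, the following hold.
\begin{enumerate}
\item The character $\psi$ is unramified and trivial on $\A_F^\times$.
\item The field $K$ is Galois over $\Q$ and contains $\sqrt{-1}$ and $\sqrt{-3}$.
\item Every prime which ramifies in $K/\Q$ is split.
\end{enumerate}
\end{lemma}

\begin{proof}
As an idele class character, $\psi$ is trivial on $F_\infty^\times$. Its restriction to $\A_F^\times$ therefore cuts out a finite totally real extension $F'/F$, and the base change of $\psi$ to $KF'$ is trivial on $\A_{F'}^\times$. By weak approximation and Krasner's lemma, there is a totally real field with arbitrarily large completions above the primes where $\psi$ ramifies. Adjoining it gives (1), which persists under further CM extensions. We can then arrange (2).

Let $m$ be $24$ times the absolute discriminant of the field obtained so far. Choose primes $r_1,r_2\nmid m$ with $r_1\equiv5\pmod{12}$ and $r_1r_2\equiv-1\pmod m$, and adjoin $\sqrt{-r_1r_2}$. The ramified primes now divide $mr_1r_2$. Those dividing $m$ split in $\Q(\sqrt{-r_1r_2})$, while $r_1$ splits in $\Q(\sqrt{-1})$ and $r_2$ splits in $\Q(\sqrt{-3})$. This gives (3).
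\end{proof}

We assume (1)--(3) and $K\subset E$ until the end of Section \ref{s:selmer}, and we identify the embeddings $\tau$ with the elements of $\Gal(K/\Q)$. Note that $F\ne\Q$, that $K/F$ is unramified at all finite places, and that inert primes are odd. If $v\nmid p$ is inert, then $\psi_\lambda$ is trivial on $G_{K_v}$, because $K_v$ has a uniformizer in $F_v$.

Fix an integer $N\geq3$ whose prime factors split completely in $K$, and a finite set $\mathcal I$ of integral ideals, supported above $N$, which represent all ideal classes of $K$. We can take $N$ prime to any given integer. If $v\mid N$ and $\fp_v^h=(\alpha)$, then $\prod\tau(\alpha)^{n_\tau}$ is not a unit, since the ideals $\tau(\fp_v)$ are distinct. Hence $\psi(\fp_v)\neq1$, and
\begin{equation}\label{eq:atN}
H^1_f(K_v,E_\lambda(\psi^{-1}))=0\qquad(v\mid N,\ \lambda\nmid N).
\end{equation}

\section{CM abelian varieties}\label{s:cm}

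Choose a CM type $\Phi_0$ of $K$ containing $1$, and let $\Phi_1=(\Phi_0\setminus\{1\})\cup\{c\}$. Let $A_0$ and $A_1$ be abelian varieties over $\bar\Q$ with complex multiplication by $\oh_K$ of these types, with polarizations inducing $c$ on $K$. Fix a finite Galois extension $H/K$ over which these data and the $N$-torsion points are defined, and over which $A_0$ and $A_1$ have good reduction everywhere.

The lattice
\[
L_0=\Hom_{\oh_K}(H_1(A_0,\Z),H_1(A_1,\Z))
\]
has rank one and carries the hermitian form $Q(u)=u^\dagger u\in F$. This form is negative at the real place given by $F\subset\C$ and positive at the others. Let $\fc$ be the fractional ideal of $F$ generated by $Q(L_0)$. After scaling the polarization of $A_1$, we may assume that it is integral.

\subsection{The Galois action}

Write $\hat K$ for the finite adeles of $K$, and use a superscript $1$ for elements of relative norm one. Let $\sigma\in G_K$, and let $f_i\colon\sigma A_i\to A_i$ be $K$-linear quasi-isogenies. Then $f_i\circ\sigma$ acts on the adelic Tate module of $A_i$ by some $g_i\in\hat K^\times$. If $g=g_1/g_0$ lies in $\hat K^1$, we call it a \emph{multiplier} of $\sigma$.

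\begin{lemma}\label{lem:multiplier}
The multipliers of any $\sigma\in G_K$ form a coset of $K^1$. There is a non-constant monomial
\[
P(\alpha)=\prod_\tau\tau(\alpha)^{a_\tau},\qquad a_\tau\geq0,\quad a_\tau a_{\bar\tau}=0,
\]
such that $\psi_\lambda(\sigma)=P(g_p)$ for all $\lambda$, whenever $\sigma$ has a multiplier $g\in\hat\oh_K^\times$.
\end{lemma}

\begin{proof}
Write $\sigma=\Art(y)$ on $K^{\mathrm{ab}}$, with $y\in\hat K^\times$. By the main theorem of complex multiplication \cite[\S18]{Shimura}, we can choose $f_i$ so that $g_i=\prod_{\tau\in\Phi_i}\tau^{-1}(y)^{\pm1}$, the sign depending only on the normalization of $\Art$. So $(y/\bar y)^{\mp1}$ is a multiplier. The $f_i$ are unique up to $K^\times$, which gives the first claim. By Hilbert 90, every multiplier has this form for a suitable $y$.

If it is a unit, then $y\in\hat F^\times\hat\oh_K^\times$, since $K/F$ is unramified. On this group $\psi_\lambda\circ\Art$ is $y\mapsto\prod\tau(y_p)^{\pm n_\tau}$, by Lemma \ref{lem:reduction}(1). We may therefore take $a_\tau=\max(\pm n_\tau,0)$ for a fixed choice of sign.
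\end{proof}

An element of $G_H$ acts on $L_0\otimes\hat\Z$ by a unit, which is one of its multipliers. Fix an $\oh_K$-linear embedding $L_0\subset\oh_K$, and use it to regard $P$ as a polynomial on $L_0$. The lemma shows that $P\colon L_0\otimes\Z_p\to\oh_\lambda(\psi)$ is $G_H$-equivariant.

\subsection{Special homomorphisms}

For a finite place $w\nmid N$ of $H$, set
\[
L_w=\Hom_{\oh_K}(A_{0,\bar k_w},A_{1,\bar k_w}),
\]
with its totally positive form $Q(u)=u^\dagger u$. These homomorphisms are defined over $k_w$, because the $N$-torsion is \cite{Silverberg}. For $0\neq u\in L_w$, let $m_w(u)$ be the largest $m$ such that $u$ lifts modulo the $m$-th power of the maximal ideal of $\oh_w$. For an inert place $v$ and $t\in F^\times$, put $\nu_v(t)=\ord_v(t\fc^{-1})$.

The next result is a variant of Gross's formula \cite{Gross}; see \cite{Howard,Cheraghi}. We include the short proof available in our unramified situation.

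\begin{lemma}\label{lem:gross}
Let $w\nmid N$ lie above the place $v$ of $K$.
\begin{enumerate}
\item If $w$ is split, then $L_w=0$.
\item If $w$ is inert, then $L_w$ has rank one. Each place $\bar w\mid w$ of $\bar\Q$ gives, through Tate modules, an isometry $\iota_{\bar w}\colon L_w\otimes\hat\Z^{(\ell)}\simeq L_0\otimes\hat\Z^{(\ell)}$. The ideal generated by $Q(L_w)$ is $\fc\fp_v$, and
\[
m_w(u)=e_w\,\frac{\nu_v(Q(u))+1}{2},\qquad e_w=\ord_w(\ell).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By the Shimura--Taniyama formula, the slope of $A_i[\fp^\infty]$, for $\fp\mid\ell$, is the proportion of the embeddings inducing $\fp$ which lie in $\Phi_i$. If $w$ is split, then $1$ induces $v$ and $c$ does not, so the two slopes at $v$ differ. A non-zero element of $L_w$ would be an isogeny, so $L_w=0$.

If $w$ is inert, both reductions are supersingular. Their homomorphisms are then computed, prime by prime, by Tate modules and Dieudonn\'e modules. This gives the rank and $\iota_{\bar w}$, and it remains to work at $\ell$. Scaling the two polarizations by totally positive elements of $F$ changes $Q$ on $L_0$ and on $L_w$ by the same factor. So we may assume that both are principal at $\ell$, and then $\fc$ is prime to $\ell$.

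Let $W=W(\bar k_w)$, with Frobenius $\sigma$. Since $\ell$ is unramified in $K$, the covariant Dieudonn\'e module of $A_i$ is $\bigoplus_\tau We_{i,\tau}$. We can choose the basis so that Verschiebung sends $e_{i,\sigma\tau}$ to $\ell e_{i,\tau}$ if $\tau\in\Phi_i$, and to $e_{i,\tau}$ otherwise. An element $u\in L_w\otimes\Z_\ell$ has the form $e_{0,\tau}\mapsto x_\tau e_{1,\tau}$, and compatibility with Verschiebung reads
\[
x_{\sigma}=\ell\,\sigma(x_1),\qquad \ell\,x_{\sigma c}=\sigma(x_c),\qquad x_{\sigma\tau}=\sigma(x_\tau)\quad(\tau\neq1,c).
\]
The $\sigma$-orbit corresponding to $v$ contains both $1$ and $c$. On it we have $\ord x_1=n$ and $\ord x_c=n+1$, where $n\geq0$ is arbitrary. On every other orbit the valuation is constant, and it can be zero. Since $\tau(Q(u))$ is a unit times $x_\tau x_{\bar\tau}$, we obtain $\nu_v(Q(u))=2n+1$ and the claim about $Q(L_w)$.

By Grothendieck--Messing theory, the $\ell$-divisible group of $A_i$ comes from the unique $\oh_K$-linear lift over $W$, whose Hodge filtration is $\bigoplus_{\tau\notin\Phi_i}We_{i,\tau}$. The map $u$ respects these filtrations modulo $\ell^j$ if and only if $\ell^j\mid x_c$. The closed subscheme of $\operatorname{Spf}W$ over which $u$ lifts is thus cut out by $\ell^{n+1}$, and $m_w(u)=e_w(n+1)$.
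\end{proof}

In particular, for $0\ne u\in L_w$ we have
\begin{equation}\label{eq:norm}
Q(u)\oh_F=\fc\,\fp_v\,\mathrm N_{K/F}(uL_w^{-1}).
\end{equation}
So $v$ is the only inert place at which $\nu_v(Q(u))$ is odd, and $Q(u)$ determines $v$.

\section{Special divisors}\label{s:divisors}

\subsection{Picard modular surfaces}

The standard hermitian space $K^2$ is hyperbolic at every finite place, because $K/F$ is unramified. It therefore contains a lattice $\Lambda$ with dual $\fc^{-1}\Lambda$. Put
\[
A_x=A_1\times(A_0\otimes_{\oh_K}\Lambda),\qquad L=L_0\oplus\Lambda,\qquad V=L\otimes\Q,
\]
and give $A_x$ the product polarization. Then $L=\Hom_{\oh_K}(H_1(A_0,\Z),H_1(A_x,\Z))$. The space $V$ has signature $(2,1)$ at one real place and is positive definite at the others. The embedding $\tau$ occurs in $\Lie A_x$ twice if $\tau=1$, once if $\tau=c$, three times if $\tau\in\Phi_0\setminus\{1\}$, and otherwise not at all.

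A basis of $A_x[N]$ makes $A_x$ an $H$-point $x$ of the moduli scheme of polarized abelian schemes with such an $\oh_K$-action and with level $N$ structure. Let $X_0/H$ be the connected component of $x$, and let $A$ be the universal abelian scheme. Then $X_0(\C)$ is a compact quotient of the ball $\bB$ of negative lines by a congruence subgroup of $\mathrm U(L)$. The fiber at $x$ of the local system $\Hom_{\oh_K}(T_pA_0,T_pA)$ is $L\otimes\Z_p$, and $G_H$ acts trivially on its summand $\Lambda\otimes\Z_p$.

\begin{proposition}\label{prop:model}
For $w\nmid N$, the surface $X_0$ has a smooth projective model over $\oh_w$ to which $A$ extends. If $w$ is inert, this model is open and closed in the corresponding moduli scheme, and it descends to $W(k_w)$ together with $A$, $A_0$ and $x$.
\end{proposition}

\begin{proof}
Since $L$ has dual $\fc^{-1}L$, the kernel of the polarization of $A$ is $A[\fc']$ for an ideal $\fc'$ of $\oh_F$. We scale the polarization by a totally positive element of $F$ to make it principal at $\ell$; this does not change $X_0$. If $\ell$ is unramified in $K$, the moduli problem is smooth over $\oh_K\otimes\Z_{(\ell)}$ by \cite[\S5]{Kottwitz}, and those of $A_0$ and $A_1$ are \'etale. This also gives the descent. If $\ell$ is ramified, then every place $v\mid\ell$ of $F$ splits in $K$, and the level there is $\mathrm{GL}_3(\oh_{F,v})$. For our signature, the moduli problem with the Eisenstein condition is then smooth by \cite[\S4]{RSZ1}; see also \cite[\S5]{RSZ2}.

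Finally, a toric part in a degeneration of $A$ would make every $\tau$ occur in $\Lie A$. This is impossible as $F\neq\Q$, so the models are proper.
\end{proof}

\subsection{Coefficients}

Let $P'(y_1,y_2)$ be a positive integer multiple of $y_1\bar y_2$ which has integral coefficients as a polynomial on $\Lambda$. Put $b_\tau=a_\tau+1$ for $\tau=1,c$, and $b_\tau=a_\tau$ otherwise. Write $V\otimes_\Q E=\bigoplus_\tau V_\tau$. Consider the polynomials on this space which are homogeneous of degree $b_\tau$ in each $V_\tau$, are harmonic at each real place, and have integral coefficients on $L\otimes\oh$. Let $R$ be the $\oh$-dual of the module of these polynomials. For $u\in L$, let $[u]\in R$ be evaluation at $u$.

The module $R$ defines a local system on $X_0(\C)$, and lisse $\oh_\lambda$-sheaves $\bT_\lambda$ on $X_0$. The product $PP'$ is one of the polynomials above, so it gives a $G_H$-equivariant map
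\begin{equation}\label{eq:pr}
\pr\colon\bT_{\lambda,x}\longrightarrow\oh_\lambda(\psi),\qquad[u_0+u']\longmapsto P(u_0)P'(u').
\end{equation}

\begin{lemma}\label{lem:vanishing}
If $X$ is a finite \'etale cover of $X_0$, then $H^0(X(\C),R)=0$ and $H^1(X(\C),R)$ is finite.
\end{lemma}

\begin{proof}
The factor of $R\otimes_\oh\C$ at the indefinite place is the representation of $\mathrm{SU}(2,1)$ of highest weight $(b_1,b_c)$. This weight is regular, as $b_1,b_c\geq1$. For a regular weight, unitary representations have relative Lie algebra cohomology only in degree $2$ \cite{VZ}. Now apply Matsushima's formula \cite[Ch.~VII]{BW}.
\end{proof}

\subsection{Modularity}

Fix $\mu\in\Lambda$ with $P'(\mu)\neq0$, and write $\Z_N=\prod_{r\mid N}\Z_r$. For $\fa\in\mathcal I$, let $\varphi_\fa$ be the characteristic function of the set of generators of $\fa L_0\otimes\Z_N$. It is invariant under units and vanishes at $0$. For $k\geq0$, let $\varphi'_k$ be the characteristic function of $\mu+N^k\Lambda\otimes\Z_N$.

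Fix $\fa$ and $k$, and set $\varphi=\varphi_\fa\otimes\varphi'_k$. This is a $G_H$-invariant function on $L/N^jL$ for some $j$. Its stabilizer in $\pi_1(X_0,x)$ defines a finite \'etale cover $X\to X_0$ with an $H$-point above $x$, which we also call $x$. The cover is geometrically connected, and Proposition \ref{prop:model} holds for it as well, apart from the added level structure.

For $t\in F$ totally positive, let $\cZ(t)$ be the scheme of pairs $(y,u)$ with $y\in X$ and
\[
u\in\Hom_{\oh_K}(A_0,A_y),\qquad Q(u)=t,\qquad\varphi(u)=1 .
\]
It is finite and unramified over $X$. It is a smooth curve, uniformized by the discs $\bB_u\subset\bB$ of lines orthogonal to $u$. The pullback of $\bT_\lambda$ to $\cZ(t)$ has the section $[u]$. Pushing forward, we obtain a divisor with coefficients $Z(t)$, defined over $H$, and a class $\cl Z(t)\in H^2(X(\C),R)$. The point $x$ does not lie on $Z(t)$, because $\Hom_{\oh_K}(A_0,A_x)=\Lambda$ and $\varphi_\fa(0)=0$.

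\begin{proposition}\label{prop:modular}
The series $\sum_t\cl Z(t)\,q^t$ is a Hilbert modular form of weight $(3+b_\tau+b_{\bar\tau})_\tau$ with values in $H^2(X(\C),R)\otimes_\oh\C$.
\end{proposition}

\begin{proof}
Regard $(V,Q)$ as a quadratic space of dimension $6$ over $F$. The ball lies in its symmetric domain and meets the orthogonal special divisors transversally along the $\bB_u$. Take first as coefficients the harmonic tensors of degree $b=b_1+b_c>0$ at the indefinite place. Funke and Millson \cite[\S\S5, 7]{FM} construct a closed Schwartz $2$-form with these coefficients, of weight $3+b$. They show that the orbit of $u$ contributes $\cl(\bB_u\otimes[u])q^{Q(u)}$ to the class of its theta series if $Q(u)$ is totally positive, and zero otherwise. We restrict this form to $\bB$ and project to bidegree $(b_1,b_c)$.

At each definite place, we multiply the Gaussian by the corresponding factor of $[u]$. Its coordinates are harmonic polynomials, so the product has weight $3+b_\tau+b_{\bar\tau}$. The theta series remains closed and automorphic. The contribution of the orbit of $u$ is computed on the quotient of $\bB$ by the stabilizer of $u$. The new factors are flat sections there, so they simply multiply that contribution.
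\end{proof}

\subsection{Galois cohomology classes}\label{ss:classes}

Let $e\geq1$ be an integer killing $H^1(X(\C),R)$. A \emph{relation} is a finite sum $Z=\sum\gamma_tZ(t)$, with $\gamma_t\in\oh$, whose class in $H^2(X(\C),R)$ is zero. Let $U$ be the complement of the divisors occurring in $Z$. We have an exact sequence of $G_H$-modules
\[
H^1(\bar X,\bT_\lambda(1))\longrightarrow H^1(\bar U,\bT_\lambda(1))\xrightarrow{\ \res\ }H^2_{\bar X\setminus\bar U}(\bar X,\bT_\lambda(1))\longrightarrow H^2(\bar X,\bT_\lambda(1)).
\]
The cycle $Z$ gives an invariant element of the third group, which maps to zero in the fourth. If $\xi_0$ is a preimage, then $\xi=e\xi_0$ is invariant. Since $H^0(\bar U,\bT_\lambda)=0$, the Hochschild--Serre spectral sequence identifies $\xi$ with a class in $H^1(U,\bT_\lambda(1))$. We define
\[
\kappa_\lambda(Z)=\pr(x^*\xi)\in H^1(H,\oh_\lambda(\psi)(1)).
\]

\section{Local monodromy}\label{s:local}

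In this section we compute the ramification of $\kappa_\lambda(Z)$ at all places $w\nmid N$.

Let $M$ be an $E_\lambda$-representation of $G_{H_w}$ which is unramified if $w\nmid p$ and crystalline if $w\mid p$. Put $D_w(M)=M^{G_{H_w}}$ in the first case and $D_w(M)=D_{\mathrm{cris}}(M)^{\phi=1}$ in the second. Write $H^1_g$ for the group of de Rham classes if $w\mid p$, and for all of $H^1$ otherwise. The extension attached to a class in $H^1_g(H_w,M(1))$ is semistable, and its monodromy operator defines a map
\[
\partial_w\colon H^1_g(H_w,M(1))\longrightarrow D_w(M)
\]
with kernel $H^1_f(H_w,M(1))$. We normalize it to be $\ord_w$ on Kummer classes. Under a finite extension of $H_w$ it is multiplied by the ramification index.

\subsection{Local systems on curves}

Let $\cC$ be a smooth projective curve over $\oh_w$ with geometrically connected generic fiber $C$, and let $f\colon\cA\to\cC$ be an abelian scheme. Let $\bV$ be a summand of $R^if_*E_\lambda(j)$ on $C$, cut out by a linear combination of endomorphisms of $\cA$. If two sections $x,y$ of $\cC$ have intersection number $(x\cdot y)>0$, then $\cA_x$ and $\cA_y$ have the same special fiber. This identifies $D_w(\bV_x)$ with $D_w(\bV_y)$.

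\begin{lemma}\label{lem:curve}
Suppose that $H^0(\bar C,\bV)=H^2(\bar C,\bV)=0$. Let $Y$ be a non-empty finite set of sections of $\cC$, and let $x\notin Y$ be another section. Assume either that $x$ meets no element of $Y$, or that $\cC$, $\cA$ and the given endomorphisms descend to $W(k_w)$. Then, for every $\xi\in H^1(C\setminus Y,\bV(1))$, the class $x^*\xi$ lies in $H^1_g$ and
\[
\partial_w(x^*\xi)=\sum_{y\in Y}(x\cdot y)\res_y(\xi).
\]
\end{lemma}

\begin{proof}
The relative cohomology group $M_Y=H^1(\bar C\setminus Y,x;\bV(1))$ is an extension of $H^1(\bar C\setminus Y,\bV(1))$ by $\bV_x(1)$, and $x^*\xi$ is the pullback of this extension along $\xi$. Since $H^2(\bar C,\bV)=0$, any residue at a single point occurs, so $M_Y$ is the sum of its subrepresentations $M_y$ for $y\in Y$. It thus suffices to show that $M_y$ is semistable, with monodromy operator $m\cdot\res_y$ for $m=(x\cdot y)$. Signs are fixed by the case of Kummer classes.

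Suppose that $w\nmid p$. As $(\cC,y)$ is a smooth proper pair, every class $\xi'\in H^1(\bar C\setminus y,\bV(1))$ extends to $\cC\setminus y$ over the strict henselization of $\oh_w$. On the strict localization of $\cC$ at the reduction of $x$, the sheaf $\bV$ is constant. There $\xi'$ is zero if $m=0$. Otherwise it is $\res_y(\xi')$ times the Kummer class of a local equation $z$ of $y$. Since $\ord_wz(x)=m$, the claim follows.

Suppose that $w\mid p$. Up to a twist, $M_y$ is a summand of the cohomology of the pair $(\cA_{C\setminus y},\cA_x)$, cut out by endomorphisms. Both varieties have semistable models over $\oh_w$: the first is $\cA$ with the horizontal divisor $\cA_y$, and the second is $\cA_x$. By the semistable comparison theorem for diagrams of varieties \cite{Beilinson,NN}, the representation $M_y$ is semistable, and its $(\phi,N)$-module is the corresponding summand of the relative Hyodo--Kato cohomology of the log special fibers. The comparison respects residues \cite{DN}.

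If $m=0$, the diagram of log special fibers comes by base change from $k_w$ with its trivial log structure, so the monodromy vanishes. Let $m>0$. Lift the reduction of $y$ to a section $y'$ over $W=W(k_w)$, with local equation $z$. The diagram of log special fibers then deforms over $W[[T]]$, with its log structure along $T=0$. We keep $(\cA,\cA_{y'})$ constant, and we replace $x$ by a section $x_T$ with $z(x_T)$ equal to a suitable unit times $T^m$. The monodromy operator is the residue at $T=0$ of the Gauss--Manin connection on the relative de Rham cohomology of this family \cite[\S3]{HK}.

Let $\cV$ be the de Rham realization of $\bV$. Our summand is an extension of the constant connection with fiber $H^1_{\mathrm{dR}}(C\setminus y',\cV)$ by $x_T^*\cV$, and the latter has no pole at $T=0$. Represent a constant class near $y'$ by a $\cV$-valued form $\omega$ with a logarithmic pole, and lift it with component zero along $x_T$. The connection sends this lift to $x_T^*\omega$, whose residue at $T=0$ is $m\res_{y'}\omega$.
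\end{proof}

\subsection{The boundary formula}

For an inert place $w$ of $H$, define the invertible $\oh$-module
\[
\cD_w=\bigotimes_\tau(L_w\otimes_{\oh_K,\tau}\oh)^{\otimes a_\tau},
\]
and write $P(u)\in\cD_w$ for the tensor attached to $u\in L_w$. Put $\cD_w=0$ for split $w$, and $\cD=\bigoplus_w\cD_w$. The \'etale or crystalline realization of homomorphisms gives $\oh$-linear maps
\[
\rho_{w,\lambda}\colon\cD\longrightarrow\cD_w\longrightarrow D_w(E_\lambda(\psi)).
\]
We evaluate $\varphi_\fa$ on $L_w$ through $\iota_{\bar w}$, and define
\[
\cE_\fa=\sum_{w\text{ inert}}\ \sum_{0\neq u\in L_w}\varphi_\fa(u)\,m_w(u)\,P(u)\,q^{Q(u)},
\qquad
\theta_k=\sum_{u'\in\mu+N^k\Lambda}P'(u')\,q^{Q(u')}.
\]
By \eqref{eq:norm}, each coefficient of $\cE_\fa$ is a finite sum, so it lies in $\cD$.

\begin{proposition}\label{prop:boundary}
Let $Z=\sum\gamma_tZ(t)$ be a relation. For all $\lambda$ and all $w\nmid N$, the class $\kappa_\lambda(Z)$ lies in $H^1_g$ at $w$, and
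\[
\partial_w\kappa_\lambda(Z)=\rho_{w,\lambda}\Big(e\sum_t\gamma_t\,(\theta_k\cE_\fa)[t]\Big).
\]
\end{proposition}

\begin{proof}
Let $\cX$ be the smooth model of $X$ over $\oh_w$, and let $\bar x$ be the reduction of $x$. The definition of $\cZ(t)$ extends to give a scheme which is finite and unramified over $\cX$. Its points above $\bar x$ are the vectors
\[
u=u_0+u'\in L_w\oplus\Lambda,\qquad Q(u)=t,\quad\varphi(u)=1 .
\]
Its image does not contain the special fiber. Indeed, if it did, a subgroup of finite index in the geometric fundamental group of that fiber would fix a non-zero vector of $V\otimes\Q_r$, for $r\mid N$. By specialization the same would hold for $\bar X$, whose monodromy has Zariski closure containing $\mathrm{SU}(V)$.

After an unramified extension, Bertini's theorem gives a smooth hypersurface section $\cC\subset\cX$ which contains $x$ and whose special fiber lies in none of the images of the $\cZ(t)$ with $\gamma_t\neq0$. If $w$ is inert, we choose it over $W(k_w)$. The sheaf $\bT_\lambda[1/p]$ is a summand of the sheaf $\bV$ attached to $\bigotimes_\tau\Sym^{b_\tau}V_\tau$, and $\bV$ is cut out by endomorphisms from the cohomology of a power of $A_0\times A^\vee$. This representation has two irreducible constituents, of highest weights $(b_\tau)$ and $(a_\tau)$, and neither is trivial. Since $\pi_1(\bar C)\to\pi_1(\bar X)$ is surjective, we get $H^0(\bar C,\bV)=H^2(\bar C,\bV)=0$.

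A finite extension of $H_w$ multiplies both sides of the formula by its ramification index. So we may assume that the points where $C$ meets these divisors are rational, and apply Lemma \ref{lem:curve} to the restriction of the class $\xi$ of Section \ref{ss:classes}. If $w$ is split, then $L_w=0$ and $\varphi_\fa(0)=0$, so none of these points reduces to $\bar x$. Both sides are then zero.

Let $w$ be inert, and let $u$ be a point of $\cZ(t)$ above $\bar x$. Let $I$ be the ideal of the completed local ring of $\cX$ at $\bar x$ which defines the locus where $u$ lifts, and let $\mathfrak m$ be the maximal ideal. The obstruction to lifting $u$ modulo $\mathfrak mI$ is an $\oh_K$-linear map from the Hodge filtration of $A_0$ to $\Lie A$. These two modules have only the embedding $c$ in common, and it occurs once in each. Hence $I/\mathfrak mI$ is cyclic and $I=(f_u)$ is principal, as in \cite[\S3]{KR}.

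If $y\in C$ reduces to $\bar x$, then
\[
\res_y(\xi|_C)=e\sum_t\gamma_t\sum_u\ord_y(f_u|_C)\,[u],
\]
where $u$ runs over the points of $\cZ(t)$ above $\bar x$. By the choice of $\cC$, the restriction $f_u|_\cC$ is non-zero on the special fiber. Weierstrass preparation then gives
\[
\sum_y(x\cdot y)\ord_y(f_u|_C)=\ord_wf_u(x)=m_w(u_0),
\]
the last equality because $u'$ lifts to characteristic zero. Thus
\[
\partial_w(x^*\xi)=e\sum_t\gamma_t\sum_um_w(u_0)[u].
\]
Applying \eqref{eq:pr} gives the result.
\end{proof}

\section{Generating series}\label{s:series}

Let $\cB\subset\cD$ be the $\oh$-module generated by the elements $e\sum\gamma_t(\theta_k\cE_\fa)[t]$, for all $\fa\in\mathcal I$, all $k\geq0$ and all relations on the corresponding surfaces. The goal of this section is the following theorem, in which no prime $\lambda$ appears.

\begin{theorem}\label{thm:flach}
There is an integer $\Delta\geq1$ such that every coefficient of every $\cE_\fa$ vanishes in $(\cD/\cB)[1/\Delta]$.
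\end{theorem}

Fix $\fa$ and an $\oh$-linear map $f\colon\cD/\cB\to\C$, and put $g=f(\cE_\fa)$.

\begin{lemma}\label{lem:modular}
The series $g$ is a Hilbert modular form of weight $(1+a_\tau+a_{\bar\tau})_\tau$.
\end{lemma}

\begin{proof}
The coefficients of $G_k=\theta_kg$ satisfy every $\oh$-linear relation which holds among the classes $\cl Z(t)$. So $G_k$ is the image of the series of Proposition \ref{prop:modular} under a linear form, and it is modular. As $P'$ is harmonic, $\theta_k$ is modular of weight $4$ at the distinguished real place and $2$ at the others.

The identities $G_k\theta_j=G_j\theta_k$ hold formally, hence as functions. At any point, $\theta_k$ tends to $P'(\mu)q^{Q(\mu)}\neq0$ as $k\to\infty$, so the $\theta_k$ have no common zero. The quotients $G_k/\theta_k$ therefore glue to a holomorphic function, which is modular of the stated weight. It is holomorphic at the cusps by Koecher's principle. Its expansion is $g$, because the ring of formal series is a domain.
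\end{proof}

\begin{proposition}\label{prop:zero}
We have $g=0$.
\end{proposition}

\begin{proof}
Fix an inert place $v$, and set
\[
\vartheta=\sum_{w\mid v}e_w\sum_{u\in L_w}\varphi_\fa(u)f(P(u))\,q^{Q(u)}.
\]
By Lemma \ref{lem:gross} and \eqref{eq:norm},
\begin{equation}\label{eq:linear}
g[t]=\frac{\nu_v(t)+1}{2}\,\vartheta[t]\qquad\text{whenever $\nu_v(t)$ is odd.}
\end{equation}
Every $t$ in the support of $g$ has this property for some $v$. So it suffices to show that $\vartheta=0$.

Let $\Theta$ be the span of the theta series $\sum_u\phi(u)P(u)q^{Q(u)}$ of the binary spaces $L_w\otimes\Q$, for $w\mid v$. Here $\phi$ is any Schwartz function on the finite adelic points, and $P$ is made scalar-valued by a choice of basis. The polynomial $P$ is harmonic and vanishes at $0$. Hence $\Theta$ is a space of cusp forms of the same weight as $g$, stable under $\SL_2(F)$, and $\vartheta\in\Theta$.

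Every modular form of this weight has an orthogonal projection to $\Theta$ for the Petersson product. Indeed, for a form of level $\Gamma$, we project to the finite-dimensional space $\Theta^\Gamma$, and averaging over $\Gamma$ shows that the difference is orthogonal to all of $\Theta$. This projection commutes with $\SL_2(F)$. Let $g'\in\Theta$ be the projection of $g$.

Choose a fractional ideal containing the supports of $g$, $g'$ and $\vartheta$. On this ideal, the condition $\nu_v(t)=j$ depends only on the image of $t$ in a finite quotient. The operator which retains the terms with $\nu_v(t)=j$ is therefore a finite linear combination of translations by elements of $F$, so it commutes with the projection. It follows that \eqref{eq:linear} also holds with $g'$ in place of $g$.

Now let $\alpha\in\oh_F$ generate $\fp_v^h$ with $h\geq1$. After replacing $\alpha$ by a power, multiplication by $\alpha$ fixes, away from $v$, the finitely many Schwartz functions which define $g'$ and $\vartheta$. At $v$ these functions are constant near $0$. Since $v$ is inert, a vector $u$ is near $0$ as soon as $Q(u)$ is. Using the bijection $u\mapsto\alpha u$, we get
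\begin{equation}\label{eq:periodic}
g'[\alpha^2t]=P(\alpha)\,g'[t]\qquad\text{for $\nu_v(t)$ large.}
\end{equation}
For $\vartheta$ the same identity holds whenever $\nu_v(t)\geq1$, since every vector of such norm lies in $L_w$ at $v$.

Suppose that $\vartheta[t]\neq0$. Then $\nu_v(t)$ is odd and positive, and for all $n\geq0$ we find
\[
P(\alpha)^{-n}g'[\alpha^{2n}t]=\Big(\frac{\nu_v(t)+1}{2}+nh\Big)\vartheta[t].
\]
The left side is eventually constant by \eqref{eq:periodic}, and the right side is not. So $\vartheta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flach}]
As $\mathcal I$ is finite, we may fix $\fa$. Proposition \ref{prop:zero} holds for every $f$, so each coefficient of $\cE_\fa$ is torsion in $\cD/\cB$.

Fix $k$ so large that $\mu$ is the unique vector of $\mu+N^k\Lambda$ at which $\operatorname{tr}Q$ is minimal. The $\oh$-module $H^2(X(\C),R)$ is finitely generated, so finitely many of the classes $\cl Z(t)$ generate all the others. By the definition of $\cB$, the coefficients of $\theta_k\cE_\fa$ then span a finitely generated submodule of $(\cD/\cB)[1/e]$. This submodule is torsion. Hence $\theta_k\cE_\fa$ vanishes in $(\cD/\cB)[1/\Delta]$ for some integer $\Delta$, which we take to be divisible by $P'(\mu)$.

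The coefficient of $\theta_k\cE_\fa$ at $t+Q(\mu)$ is $P'(\mu)\cE_\fa[t]$ plus a combination of coefficients $\cE_\fa[t']$ with $\operatorname{tr}t'<\operatorname{tr}t$. The theorem follows by induction on $\operatorname{tr}t$.
\end{proof}

\section{Selmer groups}\label{s:selmer}

Let $\lambda\nmid N$ and $\chi=\psi_\lambda^{-1}$. We treat two cases together:
\begin{enumerate}
\item[(a)] $M=E_\lambda$, with no further condition on $\lambda$;
\item[(b)] $M=E_\lambda/\oh_\lambda$, where $p\nmid\Delta$, $p>[H:K]\cdot\#\mu(K)$, the prime $p$ is coprime to the ideals $\fa L_0\subset\oh_K$ for $\fa\in\mathcal I$, and $\chi^2\not\equiv1\pmod\lambda$.
\end{enumerate}
Here $\mu(K)$ is the group of roots of unity of $K$. Case (b) excludes only finitely many $\lambda$, since $\psi^2$ takes some value other than $1$. Let $s\in H^1_f(K,M(\chi))$.

If $\bar w$ is a place of $\bar\Q$ above an inert place $v\nmid p$ of $K$, then $\chi$ is trivial on its decomposition group, and $s$ restricts there to an unramified homomorphism. So $s(\Frob_{\bar w})\in M$ is well-defined, and
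\begin{equation}\label{eq:conj}
s(\Frob_{\sigma\bar w})=\chi(\sigma)\,s(\Frob_{\bar w})\qquad(\sigma\in G_K).
\end{equation}

\begin{proposition}\label{prop:frob}
We have $s(\Frob_{\bar w})=0$ for every inert $\bar w\nmid p$.
\end{proposition}

\begin{proof}
For each $w\nmid N$, choose $\tilde s_w\in H^1_f(H_w,E_\lambda(\chi))$ mapping to the localization of $s$. The local Tate pairing with $\tilde s_w$ kills $H^1_f(H_w,E_\lambda(\psi)(1))$ \cite[Prop.~3.8]{BK}. On $H^1_g$ it is therefore of the form $l_w\circ\partial_w$, for a linear form $l_w$ on $D_w(E_\lambda(\psi))$. Let $f_s\colon\cD\to M$ be the $\oh$-linear map induced by $\sum_wl_w\circ\rho_{w,\lambda}$.

For any relation $Z$, the local invariants of $s\cup\kappa_\lambda(Z)$ sum to zero. Those above $N$ vanish by \eqref{eq:atN}. By Proposition \ref{prop:boundary}, it follows that $f_s$ kills $\cB$. As $\Delta$ acts invertibly on $M$, Theorem \ref{thm:flach} gives $f_s(\cE_\fa)=0$ for all $\fa$.

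Let $\bar w$ lie above the places $w$ of $H$ and $v$ of $K$. Choose $\fa\in\mathcal I$ and $u\in L_w$ with $\oh_Ku=\fa L_w$, and put $t=Q(u)$. Then $\varphi_\fa(u)=1$ and $m_w(u)=e_w$. Up to a fixed sign, the pair $(w,u)$ contributes
\begin{equation}\label{eq:term}
[H_w:K_v]\cdot P(\iota_{\bar w}(u)_p)\cdot s(\Frob_{\bar w})
\end{equation}
to $f_s(\cE_\fa[t])$. We claim that every pair $(w',u')$ occurring in $\cE_\fa[t]$ contributes the same amount.

By \eqref{eq:norm} and the condition $\varphi_\fa(u')=1$, we have $w'\mid v$ and $\oh_Ku'=\fa L_{w'}$. Choose $\sigma\in G_K$ with $\sigma\bar w\mid w'$, and quasi-isogenies $f_0,f_1$ defining a multiplier $g$ of $\sigma$. The element $u''=f_1\circ\sigma(u)\circ f_0^{-1}$ of $L_{w'}\otimes\Q$ satisfies $\iota_{\sigma\bar w}(u'')=g\,\iota_{\bar w}(u)$. In particular $Q(u'')=t$, so $u'\in K^1u''$. After changing the multiplier, we have
\[
\iota_{\sigma\bar w}(u')=g\,\iota_{\bar w}(u).
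\]
Both vectors generate $\fa L_0\otimes\hat\Z^{(\ell)}$, so $g$ is a unit away from $\ell$. It is also a unit at $\ell$, since it has norm one and $\ell$ is inert. Lemma \ref{lem:multiplier} now gives $P(g_p)=\chi(\sigma)^{-1}$, and the claim follows from \eqref{eq:conj}.

There are at most $\#\mu(K)$ vectors $u'$ for each $w'$. So $f_s(\cE_\fa[t])=0$ reads
\[
n\cdot P(\iota_{\bar w}(u)_p)\cdot s(\Frob_{\bar w})=0,\qquad1\leq n\leq[H:K]\cdot\#\mu(K).
\]
In both cases (a) and (b), the first two factors act invertibly on $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Represent $s$ by a cocycle, which is unramified outside $p$. The Frobenius elements over $F$ at inert places are dense in the non-trivial coset of $G_K$, modulo inertia outside $p$, and their squares are the elements $\Frob_{\bar w}$. By Proposition \ref{prop:frob} and continuity, $s((\sigma c)^2)=0$ for all $\sigma\in G_K$. For $h\in\ker\chi$ this says that $s(chc)=-s(h)$.

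Apply this to $\sigma h\sigma^{-1}$, and use $\chi(c\sigma c)=\chi(\sigma)^{-1}$. We obtain
\[
\big(\chi(\sigma)-\chi(\sigma)^{-1}\big)\,s(h)=0\qquad(\sigma\in G_K,\ h\in\ker\chi).
\]
In both cases we can choose $\sigma$ such that $\chi(\sigma)^2-1$ acts invertibly on $M$. So $s$ vanishes on $\ker\chi$, and it comes from $H^1(\chi(G_K),M(\chi))$. This group is killed by $\chi(\sigma)-1$, because $\chi(G_K)$ is abelian. Hence $s=0$.

Case (b) shows that $\Sel_\lambda(K,\psi^{-1})=0$ for all but finitely many $\lambda$. Since $N$ can be chosen prime to any given $p$, case (a) shows that $\Sel_\lambda(K,\psi^{-1})$ is finite for every $\lambda$. Replacing $\psi$ by $\psi^{-1}$ completes the proof.
\end{proof}

\section{Corollaries}\label{s:cor}

We return to an arbitrary CM field $K$, of degree $2d$.

\begin{proof}[Proof of Corollary \ref{cor:twist}]
The generalized Cassels--Tate pairing \cite{Flach90} puts $\Sha(K,\psi(1))$ and $\Sha(K,\psi^{-1})$ in perfect duality, prime by prime. So the first group is finite by Theorem \ref{thm:main}.

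Let $r$ be the number of pairs $\{\tau,\bar\tau\}$ with $n_\tau=0$. Let $\delta=1$ if $\psi=1$, and $\delta=0$ otherwise. For $M=E_\lambda(\psi)(1)$, Poitou--Tate duality \cite[II.2.2]{FPR} gives
\[
\dim H^1_f(K,M)-\dim H^1_f(K,E_\lambda(\psi^{-1}))=\sum_{v\mid p}\dim_{E_\lambda}\big(D_{\mathrm{dR},v}(M)/\Fil^0\big)-d-\delta .
\]
The second term on the left is zero. Each pair $\{\tau,\bar\tau\}$ contributes $2$ to the sum if $n_\tau=0$, and $1$ otherwise. Hence $\dim H^1_f(K,M)=r-\delta$. On the other hand, the archimedean factors of $L(\psi^{-1},s)$ are the $\Gamma_\C(s+|n_\tau|)$, and $L(\psi,s)$ has order $-\delta$ at $s=1$. The functional equation gives $\ord_{s=0}L(\psi^{-1},s)=r-\delta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:geom}]
Enlarge $K$ by roots of unity. By the theory of complex multiplication and by Weil's theorem on Jacobi sums \cite{Weil}, there are $E$ and finitely many Hecke characters $\psi_j$ of $K$ of weight zero such that
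\[
H^{2i}(\bar Y,E_\lambda(i))\simeq\bigoplus_jE_\lambda(\psi_j)\qquad\text{for all }\lambda.
\]
For all but finitely many $\lambda$, distinct $\psi_j$ remain distinct modulo $\lambda$. Every stable lattice is then isomorphic to $\bigoplus_j\oh_\lambda(\psi_j)$. So Theorem \ref{thm:main} shows that $\Sel(K,H^{2i}(Y)(i))$ is finite, and restriction from $k$ to $K$ has finite kernel. The claim about $\Sha$ follows from the same result in the complementary degree, by Poincar\'e duality and \cite{Flach90}.
\end{proof}

\end{document}
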